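\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,enumerate,fullpage}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\HH{\mathbb{H}}
\newcommand\CP{\mathbb{CP}}
\newcommand\RP{\mathbb{RP}}
\newcommand\cH{\mathcal H}
\newcommand\fR{\mathfrak R}
\newcommand\Pin{\mathrm{Pin}(2)}
\newcommand\ep{\mathrm{ep}}
\newcommand\Ind{\operatorname{Ind}}
\newcommand\inddiff{\operatorname{inddiff}}
\newcommand\Diff{\operatorname{Diff}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Positive scalar curvature via families of monopoles]
{Positive scalar curvature metrics in dimension four\\ via families of monopoles}
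\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove two theorems about the space $\fR^+(X)$ of positive scalar curvature metrics on a
closed $4$-manifold $X$. The first is a rigidity theorem: if $X$ is spin and $b_2(X)=0$, then
Hitchin's index difference $\fR^+(X)\to\Omega^{\infty+5}KO$ is null-homotopic on every compact
family. In particular it vanishes on all homotopy groups of $\fR^+(S^4)$, so the theorem of
Botvinnik, Ebert and Randal-Williams is false in dimension four. The same argument shows that no
exotic sphere with non-zero $\alpha$-invariant comes from a family of diffeomorphisms of $D^4$,
and that the end-periodic rho invariants of $S^1\times S^3/\Gamma$ are the same for all metrics of
positive scalar curvature. The second theorem says that $\fR^+(X)$ is not contractible when $X$ is
$\CP^2$, $S^2\times S^2$, or a connected sum of copies of these. Both theorems are obtained from
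the $K$-theoretic degree of the Seiberg--Witten map.
\end{abstract}

\keywords{positive scalar curvature, index difference, end-periodic rho invariant,
Seiberg--Witten equations, equivariant $K$-theory, Gromoll filtration}
\maketitle
\tableofcontents

%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%

Let $\fR^+(M)$ denote the space of metrics of positive scalar curvature (PSC) on a closed
manifold $M$. For spin manifolds, most of what is known about this space has been learned from the
Dirac operator. Hitchin \cite{Hi} observed that a family of PSC metrics determines a class in real
$K$-theory. In dimension $d$ this gives the \emph{index difference}
\[
\inddiff\colon \fR^+(M)\longrightarrow\Omega^{\infty+d+1}KO .
\]
Rho invariants are close relatives of this map. They were used to separate components of
$\fR^+(M)$ by Botvinnik--Gilkey \cite{BG} in odd dimensions and, in their end-periodic form, by
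Mrowka--Ruberman--Saveliev \cite{MRS} and Hallam--Mathai \cite{HM} in even dimensions.
For $d\ge6$, Botvinnik, Ebert and Randal-Williams \cite{BERW} proved that the index difference is
non-zero on $\pi_k$ whenever its target $KO_{k+d+1}$ is non-zero; see Perlmutter \cite{Pe} for
$d=5$. For $d=3$ the space is empty or contractible, by Bamler--Kleiner \cite{BK}.

Dimension four is not covered by either theorem. The results of \cite{HM} on components assume
$d\ge6$, and the four-dimensional examples in \cite{MRS} require connected sums with many copies
of $S^2\times S^2$. Gauge theory shows that $\fR^+(X)$ has interesting topology for certain large
connected sums $X$; see Ruberman \cite{Ru} and Auckly--Ruberman \cite{AR}. Recently Kang, Park and
Taniguchi \cite{KPT} found an exotic diffeomorphism of $S^4$. It is detected by the invariant of
Lin--Mukherjee \cite{LM}, and it follows that $\fR^+(S^4)$ is disconnected. One might therefore
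expect the Dirac operator to detect as much for $S^4$ as it does for higher dimensional spheres.

We show that its index detects nothing at all. For every closed spin $4$-manifold with $b_2=0$,
the index difference vanishes on every compact family of PSC metrics (Theorem \ref{thm:inddiff}).
This includes the $\Z/2$-valued invariants as well as the integer ones. The result is a special
case of a vanishing theorem for the relative family index (Theorem \ref{thm:main}), which has two
further consequences. The $\alpha$-invariant is zero on every exotic sphere that arises from
$\pi_*\Diff_\partial(D^4)$, in contrast with the theorem of Crowley--Schick--Steimle \cite{CSS}
for $D^6$ (Theorem \ref{thm:alpha}). Also, the end-periodic rho invariants of manifolds such as
$S^1\times S^3/\Gamma$ do not depend on the PSC metric (Theorem \ref{thm:rho}). So the dimension
restriction in \cite{HM} and the connected sums in \cite{MRS} cannot be removed from those
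arguments.

Our second result goes in the opposite direction. The space $\fR^+(X)$ is not contractible for
$X=\CP^2$, for $X=S^2\times S^2$, or for any connected sum of copies of these two manifolds
(Theorem \ref{thm:noncontr}). We know of no earlier result of this kind for $\CP^2$ or for
$S^2\times S^2$.

Both results come from pulling back a Thom class by the Seiberg--Witten map. This idea goes back to
Furuta \cite{Fu}, Bryan \cite{Br} and Bauer--Furuta \cite{BF}. The closest earlier work to our
vanishing theorem is that of Baraglia \cite{Ba1,Ba2}, who applied it to families and obtained, in
particular, the vanishing of Chern classes of the index for families of definite manifolds. The
new points here are the version relative to PSC metrics and the refinement to quaternionic
$K$-theory, where the $\alpha$-invariant lives. The second result uses the involutions and the
real degree of Miyazawa \cite{Mi}. Passing from the real degree to an invariant of a family is
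an idea of \cite{KPT}, where the base is a circle. We use a real projective space as base; see
\cite{KPT2} for a related use of homotopy coherent actions.

Section \ref{families} reviews the index difference and the monopole map, and constructs finite
dimensional models. Section \ref{degree} contains the $K$-theory. The vanishing theorem is proved in
Section \ref{vanishing} and applied to positive scalar curvature in Section \ref{PSC}.
Section \ref{real} proves the non-contractibility theorem. We do not decide whether the untwisted
index difference vanishes when $b_2>0$, and Section \ref{real} does not cover the manifolds
$k\CP^2\#k\overline{\CP}{}^2$.

%%%%%%%%%%%%%
\section{Families of monopole maps}\label{families}
%%%%%%%%%%%%%

\subsection{Review of the index difference}

Parameter spaces are compact and metrisable throughout, and $b_2$ is the rational Betti number.

\begin{definition}
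A \emph{spin family} over $B$ is a fibre bundle $E\to B$ whose fibre is a closed connected
$4$-manifold $X$ and whose structure group is $\Diff(X)$, together with a spin structure on the
vertical tangent bundle and a fibrewise metric that varies continuously in the $C^\infty$ topology.
\end{definition}

The spinor bundles $S^\pm$ are quaternionic, and the Dirac operators $D^+$ of the fibres are
$\HH$-linear. Suppose that the metrics are PSC over a closed subset $B_+\subset B$. Then $D^+$ is
invertible over $B_+$ by the Lichnerowicz formula, so there is a relative family index \cite{AS}
\[
\Ind(E,B_+)\in KSp(B,B_+)=KO^{-4}(B,B_+).
\]

\begin{definition}\label{def:inddiff}
Let $X$ be spin, fix $g_*\in\fR^+(X)$, and let $b\mapsto g_b$ be a map $B\to\fR^+(X)$. Its
\emph{index difference} is the relative index of the family of metrics $(1-t)g_*+tg_b$. It lies in
\[
KSp(B\times[0,1],B\times\{0,1\})=KO^{-5}(B)=[B,\Omega^{\infty+5}KO].
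\]
\end{definition}

This class is the composite of $B\to\fR^+(X)$ with the map $\inddiff$ of the introduction.

\subsection{Review of the monopole map}\label{monopole}

Let $X$ be a closed Riemannian $4$-manifold with a spin$^c$ structure and a spin$^c$ connection $A$.
Write $\omega$ for half the self-dual part of the curvature of the determinant line bundle. Put
\[
\cH=L^2_4(S^+)\oplus\{a\in L^2_4(iT^*X): a\text{ is coexact}\},\qquad
\cH'=L^2_3(S^-)\oplus L^2_3(i\Lambda^+).
\]
The \emph{monopole map} is $l+c\colon\cH\to\cH'$, where
\[
l(\phi,a)=(D_A^+\phi,\ d^+a),\qquad c(\phi,a)=(a\cdot\phi,\ \omega-q(\phi)),
\]
and $q$ is the usual quadratic map. For a family of manifolds, $\cH$ and $\cH'$ are Hilbert bundles.
We use the following standard facts; see \cite[Section 3]{BF}.

\begin{enumerate}[(M1)]\setlength\itemsep{2mm}
\item The operator $l$ is Fredholm. On coexact forms $d^+$ is injective, with cokernel the space
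$iH^+$ of harmonic self-dual forms. The map $c$ is compact, meaning that it takes bounded sets to
relatively compact sets. The zero set of $l+c$ is bounded, uniformly in compact families.

\item The map is equivariant for the circle acting by scalars on spinors and trivially on forms.
For a spin structure and its spin connection, it is equivariant for $\Pin=S^1\cup jS^1\subset\HH$,
with $j$ acting on forms by $-1$.

\item If the metric is PSC and $\omega=0$, then $D_A^+$ is injective, and for every $s\in[0,1]$ the
only zero of $l+sc$ is the origin.
\end{enumerate}

For $s=0$, (M3) follows from the Lichnerowicz formula. For $s>0$ it follows from the
Weitzenb\"ock argument for $l+c$, because $c$ is then homogeneous of degree two and
$(l+c)(sv)=s\,(l+sc)(v)$.

\begin{definition}\label{def:collar}
Consider a family of monopole maps over $B$, and a closed set $B_+\subset B$ over which the metrics
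are PSC and $\omega=0$. Let $T$ be the union of $B$ and $B_+\times[0,1]$, with $B_+\times\{1\}$
identified with $B_+$. The \emph{collared family} over $T$ is given by the monopole map over $B$
and by $l+sc$ over $B_+\times\{s\}$. We write $T_0=B_+\times\{0\}$.
\end{definition}

By (M1) and (M3) the collared family has a bounded zero set. Over $T_0$ it is linear.

\subsection{Finite dimensional models}

We need a form of finite dimensional approximation that does not alter the map where it is already
linear.

\begin{lemma}\label{lem:model}
Let a compact Lie group $G$ act on $T$, and isometrically on Hilbert bundles $\cH,\cH'$ over $T$.
Let $l+c\colon\cH\to\cH'$ be a fibrewise map with bounded zero set, where $l$ is an equivariant
Fredholm family and $c$ is equivariant, continuous and compact. Then there is a finite dimensional
invariant space $W$ of continuous sections of $\cH'$ with the following properties.
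\begin{enumerate}[(a)]
\item If $\psi\colon T\times W\to\cH'$ is evaluation, then $l+\psi$ is fibrewise surjective. Thus
\[
V=\{(v,w)\in\cH\times W: lv+\psi w=0\}
\]
is a $G$-vector bundle over $T$. We put $p(v,w)=w$.
\item There is a proper equivariant fibrewise map $f\colon V\to T\times W$ that agrees with $p$ on
every linear subspace of a fibre of $V$ on which $c(v)$ vanishes identically.
\end{enumerate}
The space $W$ can be chosen compatibly with a given invariant splitting of $\cH'$.
\end{lemma}

\begin{proof}
Choose $R$ so that all zeros of $l+c$ have norm less than $R$. A compact perturbation of a Fredholm
family is proper on closed bounded sets. Hence there is $\varepsilon>0$ with
$\|lv+c(v)\|\ge\varepsilon$ whenever $\|v\|=R$.

Let $K\subset\cH'$ be the closure of $c(\{\|v\|\le R\})$, which is compact. Choose finitely many
continuous sections of $\cH'$ that span the cokernel of $l$ at each point, and such that every
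$y\in K$ is within $\varepsilon/2$ of one of them. Both conditions are open. By the Peter--Weyl
theorem we may therefore assume that the sections lie in a finite dimensional invariant space $W$.
We may enlarge $W$ to respect the splitting. This proves (a).

A partition of unity on $K$ gives a continuous map $e\colon K\to W$ with
$\|\psi e(y)-y\|<\varepsilon/2$. Multiply $e(y)$ by a function of $\|y\|$ with values in $[0,1]$
that vanishes at $0$ and equals $1$ on $[\varepsilon/2,\infty)$. Then average over $G$. The
resulting map $e$ is equivariant, vanishes on zero vectors, and satisfies
$\|\psi e(y)-y\|<\varepsilon$.

Choose an invariant norm on $W$ and a number $R'>\sup\|e\|$. On the ball bundle
$\{\|v\|\le R,\ \|w\|\le R'\}\subset V$ define
\[
f(v,w)=w-e(c(v)).
\]
This does not vanish when $\|w\|=R'$. A zero with $\|v\|=R$ would give $lv+\psi e(c(v))=0$, and so
$\|lv+c(v)\|<\varepsilon$, which is impossible. Thus $f$ has no zero on the boundary of the ball
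bundle. Extend it outside the ball bundle homogeneously of degree one. The extension is proper and
satisfies (b).
\end{proof}

We call $f$ a \emph{model} for $l+c$. The map $p$ has the same kernel and cokernel as $l$, and the
triple $(V,W,p)$ represents the family index of $l$, relative to any closed set over which $l$ is
invertible. Over a point, and when $l$ has index zero, the degree of $f$ is up to sign the
Leray--Schauder degree of $l+c$. The same holds for the restrictions of the two maps to the fixed
subspaces of a subgroup, provided that $l$ has index zero there.

%%%%%%%%%%%%%
\section{The $K$-theoretic degree}\label{degree}
%%%%%%%%%%%%%

For a complex vector bundle $V$ we write $\lambda_V$ for its Thom class. The restriction of
$\lambda_V$ to the zero section is $\lambda_{-1}(V)=\sum_i(-1)^i\Lambda^iV$. Multiplication by
$\lambda_V$ is an isomorphism in equivariant complex $K$-theory and, for Real bundles, in
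equivariant $KR$-theory \cite[Sections 4 and 5]{At}. A proper equivariant fibrewise map
$f\colon V\to W$ therefore has a \emph{degree} $u$ in the equivariant $K$-theory of the base,
defined by
\[
f^*\lambda_W=u\,\lambda_V .
\]

\subsection{Complex and Real bundles}

The next lemma treats two cases at once. In the first case a finite group $\Gamma$ acts on a
compact space $Y$, bundles are complex $\Gamma$-bundles, and $h=K_\Gamma$. In the second case $Y$
has an involution, bundles are Real in the sense of Atiyah, and $h=KR$.

\begin{lemma}\label{lem:complex}
Let $V_1,W_1,N$ be bundles over $Y$, with $V_1$ and $W_1$ of the same rank $n$. Let the circle act
by scalars on $V_1$ and $W_1$, and trivially on $N$. Suppose that
$f\colon V_1\oplus N\to W_1\oplus N$ is a proper fibrewise map that commutes with the circle and
with $\Gamma$, or with the circle and the involution. If $f$ is the identity on $N$, then
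$[V_1]=[W_1]$ in $h(Y)$.
\end{lemma}

\begin{proof}
We use the $S^1$-equivariant version of $h$. In the Real case the circle carries the involution
given by complex conjugation. The circle acts trivially on $Y$, so decomposition into weight spaces
identifies the equivariant group with $h(Y)[t,t^{-1}]$.

Let $u$ be the degree of $f$. Restrict the equation
$f^*\lambda_{W_1\oplus N}=u\,\lambda_{V_1\oplus N}$ to the subbundle $N$, on which $f$ is the
identity, and cancel $\lambda_N$. This gives
\[
\sum_{i=0}^n(-1)^i[\Lambda^iW_1]\,t^i\;=\;u\cdot\sum_{i=0}^n(-1)^i[\Lambda^iV_1]\,t^i .
\]
Both sums have constant term $1$. Their leading coefficients are line bundles up to sign, and hence
are units. Comparing the terms of lowest degree shows that $u$ is a polynomial with constant term
$1$. Comparing the terms of highest degree shows that $u$ has degree zero. So $u=1$, and the
coefficient of $t$ gives $[W_1]=[V_1]$.
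\end{proof}

\subsection{Quaternionic bundles}

Complex $K$-theory does not see the groups $\Z/2$ in $KSp(S^m)$. To reach them we use the element
$j$. Since $j^2=-1$, it is not a Real structure, but it becomes one after a twist over $\CP^1$.

\begin{proposition}\label{prop:quat}
Let $V_1,W_1$ be quaternionic bundles of the same rank over a compact space $Y$, with
$\Pin\subset\HH$ acting by scalars. Let $V_0$ be a real bundle on which the circle acts trivially
and $j$ acts by $-1$. Suppose that $f\colon V_1\oplus V_0\to W_1\oplus V_0$ is a proper
$\Pin$-equivariant fibrewise map that is the identity on $V_0$. Then $[V_1]=[W_1]$ in $KSp(Y)$.
\end{proposition}

\begin{proof}
Add to $f$ the identity map of a second copy of $V_0$, on which $\Pin$ acts trivially. This replaces
$V_0$ by $N=V_0\otimes\C$, with $j$ acting by complex conjugation.

Let $\Pin$ act on $S^3\subset\HH$ by left multiplication. Divide $S^3\times(V_1\oplus N)$ and
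$S^3\times(W_1\oplus N)$ by the diagonal action of the circle. Then $f$ induces a proper map
\[
\tilde f\colon(V_1\otimes\mathcal O(1))\oplus N\longrightarrow(W_1\otimes\mathcal O(1))\oplus N
\]
of bundles over $Y\times\CP^1$, where $\mathcal O(1)=(S^3\times\C)/S^1$.

The diagonal action of $j$ descends to these bundles. It is antilinear and covers the antipodal map
of $\CP^1$. Its square is the diagonal action of $-1\in S^1$, which is trivial on the quotient. So
the bundles are Real. On $V_1\otimes\mathcal O(1)$ the Real structure is $j\otimes J$, where
$J[x,z]=[jx,\bar z]$ satisfies $J^2=-1$. The map $\tilde f$ commutes with the Real structures. It
also commutes with the circle acting by scalars on $V_1$ and $W_1$, and it is the identity on $N$.
By Lemma \ref{lem:complex},
\begin{equation}\label{eq:KR}
[V_1\otimes\mathcal O(1)]=[W_1\otimes\mathcal O(1)]\quad\text{in }KR(Y\times\CP^1).
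\end{equation}

It remains to undo the twist. Let $\xi$ be a Real bundle over $Y\times\CP^1$, and give
$\mathcal O(-1)$ the structure dual to $J$. Then $\xi\otimes\mathcal O(-1)$ has an antilinear lift
of the antipodal map with square $-1$. The antipodal map is antiholomorphic. So, by averaging, there
is a family of $\bar\partial$-operators along $\CP^1$, with coefficients in
$\xi\otimes\mathcal O(-1)$, that commutes with this lift. Its family index defines a homomorphism
$KR(Y\times\CP^1)\to KSp(Y)$.

For $\xi=V_1\otimes\mathcal O(1)$ the coefficient bundle is the pullback of $V_1$. The standard
$\bar\partial$-operator then has kernel $V_1$, with its given quaternionic structure, and has no
cokernel. The same holds for $W_1$. Applying the homomorphism to \eqref{eq:KR} gives the result.
\end{proof}

%%%%%%%%%%%%%
\section{The vanishing theorem}\label{vanishing}
%%%%%%%%%%%%%

\begin{theorem}\label{thm:main}
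Let $E\to B$ be a spin family whose fibre $X$ has $b_2(X)=0$. Suppose that the metrics are PSC over a
closed, possibly empty, subset $B_+\subset B$.
\begin{enumerate}[(a)]\setlength\itemsep{2mm}
\item The relative index $\Ind(E,B_+)\in KSp(B,B_+)$ is zero.
\item Suppose that a finite group $\Gamma$ acts on the fibres by orientation preserving isometries,
and that the action is lifted to the spin structure. Let $\mathcal L\to E$ be a $\Gamma$-equivariant
Hermitian line bundle with an invariant fibrewise flat connection. Then the relative index of $D^+$
twisted by $\mathcal L$ is zero in $K_\Gamma(B,B_+)$.
\end{enumerate}
\end{theorem}

\begin{proof}
In case (a) we use the spin connection and $G=\Pin$. In case (b) we use the spin connection twisted
by $\mathcal L$ and $G=S^1\times\Gamma$. In both cases $\omega=0$. Form the collared family over $T$
as in Definition \ref{def:collar}. Let $f\colon V\to T\times W$ be a model for it that is compatible
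with the splitting of $\cH'$ into spinors and forms. Since $l$ respects this splitting, we have
\[
V=V_1\oplus V_0,\qquad W=W_1\oplus W_0,
\]
where the subscript $1$ denotes spinors and $0$ denotes forms. By invariance under $G$, the spinor
summands are quaternionic in case (a) and complex in case (b). The triple $(V_1,W_1,p)$ represents
the index in question, once the pair $(T,T_0)$ is identified with $(B,B_+)$ by collapsing the collar.

The hypothesis $b_2(X)=0$ is used twice. First, the signature vanishes. So the Dirac operator has
index zero, and $V_1$ and $W_1$ have the same rank. Second, $H^+=0$. So $d^+$ is invertible by (M1),
and $p\colon V_0\to T\times W_0$ is an isomorphism. We use it to identify these two bundles. The
non-linear term vanishes when $\phi=0$, so $f$ is the identity on $V_0$ by Lemma \ref{lem:model}(b).

Over $T_0$ the operator $l$ is invertible, by (M3) and the vanishing of the index. The non-linear
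term is zero there. Hence $f=p$ over $T_0$, and this map is a linear isomorphism. Trivialising $V$
over $T_0$ by $p$, we see that the bundles and the map $f$ descend to $Y=T/T_0$. (If $B_+$ is empty,
take $Y=T$.) The relative index is then the class $[V_1]-[W_1]$ in the $K$-theory of $Y$.

In case (a) this class is zero by Proposition \ref{prop:quat}. In case (b), add to $f$ the identity
map of a second copy of $V_0$, and apply Lemma \ref{lem:complex} with $N=V_0\otimes\C$.
\end{proof}

%%%%%%%%%%%%%
\section{Applications to positive scalar curvature}\label{PSC}
%%%%%%%%%%%%%

\subsection{Higher dimensional results in the literature}

We first recall the theorems whose four-dimensional versions will be shown to fail. They are quoted
for comparison only.

\begin{theorem}[Botvinnik--Ebert--Randal-Williams \cite{BERW}]\label{thm:BERW}
Let $M$ be a closed spin manifold of dimension $d\ge6$ with a PSC metric $g_*$. For every $k\ge0$,
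the map $\inddiff_*\colon\pi_k(\fR^+(M),g_*)\to KO_{k+d+1}$ is non-zero whenever its target is
non-zero.
\end{theorem}

Hitchin's original families were obtained by pulling back one metric by diffeomorphisms supported in
a disc. An element of $\pi_k\Diff_\partial(D^d)$ determines a diffeomorphism of $D^{k+d}$ that fixes
the boundary, and hence a homotopy sphere of dimension $k+d+1$. This defines the \emph{Gromoll map}
$\pi_k\Diff_\partial(D^d)\to\Theta_{k+d+1}$. The index difference of the pulled back family is the
$\alpha$-invariant of this homotopy sphere \cite{Hi}.

\begin{theorem}[Crowley--Schick--Steimle \cite{CSS}]\label{thm:CSS}
The composite $\pi_k\Diff_\partial(D^6)\to\Theta_{k+7}\xrightarrow{\ \alpha\ }KO_{k+7}$ is
surjective whenever $KO_{k+7}\cong\Z/2$.
\end{theorem}

Now let $M$ be a closed even dimensional spin manifold, let $\gamma\in H^1(M;\Z)$ be primitive, and
let $\sigma\colon\pi_1(M)\to U(n)$ be a representation. For a PSC metric $g$, the
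\emph{end-periodic rho invariant} is
\[
\rho^{\ep}(\sigma;M,\gamma,g)=\tfrac12\big(\eta^{\ep}(D^+_\sigma)-n\,\eta^{\ep}(D^+)\big),
\]
where $\eta^{\ep}$ is the end-periodic eta invariant of \cite{MRS}. It is constant on the components
of $\fR^+(M)$.

\begin{theorem}[Mrowka--Ruberman--Saveliev {\cite[Section 9]{MRS}}; see also \cite{HM}]\label{thm:MRS}
Let $Y$ be a spin spherical space form of dimension $4m-1\ge7$ with $\pi_1(Y)\ne1$. For a suitable
representation $\sigma$ of $\pi_1(Y)$, the invariant $\rho^{\ep}(\sigma;S^1\times Y,d\theta,g)$ takes
infinitely many values as $g$ ranges over the PSC metrics.
\end{theorem}

\subsection{Our four-dimensional results}

The following is the counterpart of Theorem \ref{thm:BERW}.

\begin{theorem}\label{thm:inddiff}
Let $X$ be a closed connected spin $4$-manifold with $b_2(X)=0$ that admits a PSC metric. Then the
index difference of every compact family $B\to\fR^+(X)$ is zero in $KO^{-5}(B)$. In particular,
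\[
\inddiff_*\colon\pi_k\big(\fR^+(S^4),g_*\big)\longrightarrow KO_{k+5}
\]
is zero for every $k\ge0$ and every base point $g_*$.
\end{theorem}

\begin{proof}
Apply Theorem \ref{thm:main}(a) to the family over $B\times[0,1]$ in Definition \ref{def:inddiff},
which is PSC over $B\times\{0,1\}$.
\end{proof}

Next is the counterpart of Theorem \ref{thm:CSS}. No curvature assumption is needed here.

\begin{theorem}\label{thm:alpha}
Let $E\to B$ be a smooth bundle of closed spin manifolds whose fibre is a connected $4$-manifold with
$b_2=0$. Then $\alpha(E)=0$. Moreover, the composite
\[
\pi_k\Diff_\partial(D^4)\longrightarrow\Theta_{k+5}\xrightarrow{\ \alpha\ }KO_{k+5}
\]
is zero for every $k\ge0$.
\end{theorem}

\begin{proof}
The spin structures of $E$ and $B$ determine one on the vertical tangent bundle. By the index theorem
for families \cite{AS} and the functoriality of the direct image in $KO$-theory, $\alpha(E)$ is the
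pairing of the family index with the fundamental class of $B$. The family index is zero by Theorem
\ref{thm:main}(a), with $B_+$ empty.

Given an element of $\pi_k\Diff_\partial(D^4)$, extend the diffeomorphisms by the identity over
$S^4$, and use them to clutch an $S^4$-bundle $E$ over $S^{k+1}$. The total space is obtained from
$S^4\times S^{k+1}$ by cutting along $S^4\times S^k$ and regluing by a diffeomorphism supported in
a disc $D^4\times D^k$. Thus $E\cong(S^4\times S^{k+1})\#\Sigma$ as a spin manifold, where
$\Sigma$ is the image of our element under the Gromoll map. Since $S^4\times S^{k+1}$ is a spin
boundary, $\alpha(\Sigma)=\alpha(E)=0$.
\end{proof}

It follows that Hitchin's construction with diffeomorphisms of a disc has zero index difference on
every spin $4$-manifold, whatever its second Betti number. Finally, here is the counterpart of
Theorem \ref{thm:MRS}.

\begin{theorem}\label{thm:rho}
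Let $X$ be a closed connected spin $4$-manifold and let $\gamma\in H^1(X;\Z)$ be primitive. Let
$X_\Gamma\to X$ be a connected finite normal covering with group $\Gamma$ and $b_2(X_\Gamma)=0$.
Then for every unitary representation $\sigma$ of $\Gamma$, the invariant
$\rho^{\ep}(\sigma;X,\gamma,g)$ has the same value for all PSC metrics $g$ on $X$.
\end{theorem}

\begin{proof}
Let $g_0,g_1$ be PSC metrics and put $g_t=(1-t)g_0+tg_1$. We identify the spinor bundles of these
metrics in the usual way. Let $Z\to X$ be the infinite cyclic cover determined by $\gamma$, and let
$F\colon Z\to\R$ be a smooth function that increases by $1$ under the generating covering
translation. Choose a smooth function $\chi\colon\R\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to
$1$ on $[1,\infty)$. For $\epsilon>0$, let $Z_\epsilon$ denote $Z$ with the metric
$g_{\chi(\epsilon F)}$.

This is an end-periodic manifold with two PSC ends. Apply the end-periodic index theorem
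\cite[Theorem A]{MRS} to $D_\sigma^+$ and to $D^+$, and let $n$ be the rank of $\sigma$. The twisting
bundle is flat, so the local terms for the first operator are $n$ times those for the second.
Subtracting gives
\[
\Ind D_\sigma^+(Z_\epsilon)-n\Ind D^+(Z_\epsilon)
=\pm\big(\rho^{\ep}(\sigma;X,\gamma,g_1)-\rho^{\ep}(\sigma;X,\gamma,g_0)\big).
\]
It is therefore enough to show that $\Ind D_\sigma^+(Z_\epsilon)=0$ for small $\epsilon$, for every
representation $\sigma$ of $\Gamma$, including the trivial one.

For $z\in S^1$ let $\mathcal L_z=Z\times_\Z\C$ be the flat line bundle over $X$ on which the
generator of $\Z$ acts by $z$. Put $B=[0,1]\times S^1$ and $B_+=\{0,1\}\times S^1$. Apply Theorem
\ref{thm:main}(b) to $X_\Gamma$, with the pullbacks of $g_t$ and $\mathcal L_z$, and pass to the
component of the index belonging to $\sigma$. We find that the family $D_{t,z}$ of Dirac operators
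of $(X,g_t)$, twisted by $\sigma$ and $\mathcal L_z$, has zero index in $K(B,B_+)$. Consequently
there is a continuous family $P_{t,z}$ of finite rank operators, vanishing over $B_+$, such that
every $D_{t,z}+P_{t,z}$ is invertible.

The Fourier--Laplace transform \cite[Section 2]{MRS} converts this family into a path of invertible
translation invariant operators
\[
L_t=D_\sigma^+(Z,g_t)+P_t\colon L^2_1(Z)\to L^2(Z),\qquad P_0=P_1=0 .
\]
The transforms of compactly supported smooth sections are dense. So after a small change of
$P_{t,z}$ we may assume that $P_t$ has a smooth kernel $k_t(x,y)$, continuous in $t$ and supported
in a fixed strip $|F(x)-F(y)|\le r$. Let $P^\epsilon$ be the operator with kernel
$k_{\chi(\epsilon F(x))}(x,y)$. This kernel has compact support, so $P^\epsilon$ is compact. We
claim that $L^\epsilon=D_\sigma^+(Z_\epsilon)+P^\epsilon$ is invertible for small $\epsilon$, which
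will finish the proof.

Choose a real function $\varphi\in C_c^\infty(\R)$ with $\sum_{i\in\Z}\varphi(x-i)^2=1$. Put
\[
\varphi_i=\varphi(\epsilon^{1/2}F-i),\qquad t_i=\chi(\epsilon^{1/2}i),\qquad
Q=\sum_i\varphi_iL_{t_i}^{-1}\varphi_i .
\]
The operators $L_t^{-1}$ are uniformly bounded. The derivatives of $\varphi_i$ are
$O(\epsilon^{1/2})$, and $\chi(\epsilon F)=t_i+O(\epsilon^{1/2})$ within distance $r$ of the support
of $\varphi_i$, as measured by $F$. Hence $L^\epsilon\varphi_i-\varphi_iL_{t_i}$ and
$\varphi_iL^\epsilon-L_{t_i}\varphi_i$ tend to zero as operators $L^2_1\to L^2$, uniformly in $i$.
Their supports have uniformly bounded overlap. It follows that $L^\epsilon Q$ and $QL^\epsilon$
tend to the identity in norm, and the claim is proved.
\end{proof}

\begin{example}
Let $X=S^1\times S^3/\Gamma$, where $S^3/\Gamma$ is a spherical space form, and take
$X_\Gamma=S^1\times S^3$. For the product metric, the end-periodic rho invariant is the ordinary rho
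invariant of the round space form \cite[Section 6.3]{MRS}. By Theorem \ref{thm:rho}, every PSC metric
on $X$ has this same invariant.
\end{example}

\begin{remark}
The hypothesis on $b_2$ cannot be dropped from Theorem \ref{thm:rho}. In the four-dimensional
examples of \cite[Section 9]{MRS}, the end-periodic rho invariants take arbitrarily many values once
sufficiently many copies of $S^2\times S^2$ have been added.
\end{remark}

%%%%%%%%%%%%%
\section{Non-contractibility using real monopoles}\label{real}
%%%%%%%%%%%%%

The degree of Section \ref{degree} carries information beyond the index. In this section we evaluate
it on an antilinear symmetry, and obtain an obstruction to families of PSC metrics.

\subsection{Review of the real degree}

\begin{definition}
Let $X$ be a closed, oriented, simply connected $4$-manifold. An \emph{admissible involution} on $X$
consists of the following data.
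\begin{enumerate}[(a)]
\item An orientation preserving smooth involution $\iota$, with non-empty two-dimensional fixed set,
that acts trivially on $H^+$ for an invariant metric.
\item A spin$^c$ structure whose Dirac operator has index zero.
\item An antilinear lift $I$ of $\iota$ to the spinor bundles, compatible with Clifford
multiplication, such that $I^2=1$.
\end{enumerate}
\end{definition}

The involution $I$ acts on imaginary forms by $-\iota^*$. For an invariant metric and an invariant
connection, the monopole map commutes with $I$. On the fixed subspace of $I$, the Dirac operator
has real index zero and $d^+$ is invertible. So the restriction of the monopole map to this subspace
has a degree, defined up to sign. Its absolute value $|\deg(\iota)|$ is the \emph{real degree} of
Miyazawa \cite{Mi}. It does not depend on the invariant metric or connection. We need the following
known results.

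\begin{theorem}[Miyazawa \cite{Mi}; for (a) see also Baraglia \cite{Ba3}]\label{thm:Mi}\leavevmode
\begin{enumerate}[(a)]
\item The real degree is multiplicative under equivariant connected sums taken at fixed points.
\item Let $\Sigma$ be the double cover of $S^4$ branched over the $1$-roll spin of the pretzel knot
$P(-2,3,7)$. Then $\Sigma$ is a homotopy $4$-sphere, and its covering involution has real degree $3$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Hughes--Kim--Miller \cite{HKM}]\label{thm:HKM}
The manifold $\Sigma\#\overline{\CP}{}^2$ is diffeomorphic to $\overline{\CP}{}^2$.
\end{theorem}

\begin{example}\label{ex:standard}
Complex conjugation on $\overline{\CP}{}^2$ is admissible, for the spin$^c$ structure whose first
Chern class is a generator. Rotation of the first factor of $S^2\times S^2$ through the angle $\pi$
is also admissible. Here we use the spin structure, and $I$ is the product of $j$ with a spin lift of
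the rotation, whose square is $-1$. Both involutions preserve a PSC metric and a connection with
$\omega=0$. By (M3), both have real degree $1$.
\end{example}

\subsection{An obstruction to symmetric families of metrics}

\begin{proposition}\label{prop:obstruction}
Let $\iota$ be an admissible involution on $X$ of real degree $d$, and put $b=b^+(X)$. Suppose that
$m>b$ and that there is a continuous map $S^m\to\fR^+(X)$, $x\mapsto g_x$, with
$g_{-x}=\iota^*g_x$. Then $2^{\lfloor m/2\rfloor}$ divides $2^{2b-1}(d^2-1)$.
\end{proposition}

\begin{proof}
Let $G=\{1,I\}$ act antipodally on the disc $B=D^{m+1}$. Write $L$ for the complex sign
representation of $G$, and also for the line bundles that it induces.

Choose an invariant metric $g_0$, and extend the family over $B$ by $g_{rx}=(1-r)g_0+rg_x$. We
identify the spinor bundles of all these metrics with those of $g_0$ by the canonical isometries
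of the tangent bundle. Fix an $I$-invariant connection on the determinant line bundle. For each
metric, add to it the unique coexact form that makes its curvature harmonic. These choices are
natural with respect to $\iota$, so we obtain a $G$-equivariant family of monopole maps over $B$.

The spaces $iH^+$ form a $G$-bundle over $B$. Since $I$ acts by $-1$ on the central fibre, this
bundle is the sum of $b$ copies of the real sign representation. The invariant section $\omega$
therefore restricts to an odd map $S^m\to\R^b$. Let $B_+\subset S^m$ be its zero set, which is
non-empty by the Borsuk--Ulam theorem. Form the collared family over $T$, and let $f\colon V\to W$ be
a $G$-equivariant model for it. The map $f\oplus f$ is a proper map $V\otimes\C\to W\otimes\C$ of
complex $G$-bundles. Let $u$ be its degree. As $T$ contracts equivariantly to the centre of $B$, we
have $u\in K_G(T)=R(G)$. We compute $u$ in two ways.

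Over $T_0\cong B_+$ the map $f$ equals $p$. By (M3) and the vanishing of the Dirac index, $p$ is a
linear injection with cokernel $iH^+$. Hence
\begin{equation}\label{eq:linear}
u=\lambda_{-1}(L^{\oplus b})=(1-L)^b\quad\text{in }K_G(B_+).
\end{equation}
In particular the virtual representations $u$ and $(1-L)^b$ have the same dimension.

Over the centre of $B$, write $V=V^+\oplus V^-$ and $W=W^+\oplus W^-$ for the eigenspaces of $I$. The
operator $l$ has index $-b$, and its restriction to the fixed subspace has index zero. So
$\dim V^+=\dim W^+$ and $\dim W^--\dim V^-=b$. The restriction of $f\oplus f$ to the fixed subspace
has ordinary degree $d^2$. Restricting the equation that defines $u$ to this subspace gives
\[
d^2\,\lambda_{-1}(W^-\otimes\C)=u\,\lambda_{-1}(V^-\otimes\C).
\]
Taking characters at $I$, we find $u(I)=2^bd^2$. The two character values determine $u$, namely
\[
u=(1-L)^b+y,\qquad\text{where }y=2^{b-1}(d^2-1)(1-L).
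\]
By \eqref{eq:linear}, the class $y$ vanishes in $K_G(B_+)$.

By continuity of $K$-theory, $y$ vanishes on a closed invariant neighbourhood $U$ of $B_+$ in $S^m$.
The section $\omega$ has no zeros outside the interior of $U$, so the Euler class $(1-L)^b$ vanishes
there. The product of the two classes is thus zero in $K_G(S^m)=K(\RP^m)$. Since $(1-L)^2=2(1-L)$,
this says that
\[
2^{2b-1}(d^2-1)(1-L)=0\quad\text{in }K(\RP^m).
\]
The class $1-L$ has order $2^{\lfloor m/2\rfloor}$ in this group \cite[Theorem 7.3]{Ad}.
\end{proof}

\subsection{The space of metrics on connected sums}

It is not necessary to know whether $\Sigma$ is the standard sphere. We only need it to disappear in
connected sums. For spin manifolds this requires the following complement to Theorem \ref{thm:HKM}.

\begin{lemma}\label{lem:dissolve}
The manifold $\Sigma\#(S^2\times S^2)$ is diffeomorphic to $S^2\times S^2$.
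\end{lemma}

\begin{proof}
Let $Y$ be the Brieskorn sphere $\Sigma(2,3,7)$, which is the double branched cover of $P(-2,3,7)$,
and put $M=Y\times S^1$. By construction, $\Sigma$ is obtained by surgery on a section of the mapping
torus of the lift of the roll to $Y$; see also \cite{Ku}. This lift pushes a point along the branch
knot, so it is isotopic to the identity of $Y$. Hence $\Sigma$ is obtained from $M$ by surgery on a
framed loop $\ell$.

By Zeeman's theorem \cite{Ze}, the $7$-twist spun trefoil is a fibred $2$-knot with closed fibre $Y$.
Its monodromy is a covering transformation of order $7$. This belongs to the circle action on $Y$ and
so is isotopic to the identity. Thus $S^4$ is also obtained from $M$ by surgery on a loop $\ell'$,
which we may take disjoint from $\ell$. The other framing of $\ell'$ gives the Gluck twist of this
knot, which is again $S^4$ by Gordon's theorem \cite{Go}.

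Give $M$ the spin structure that extends over the surgery on $\ell$, and give $\ell'$ the framing
compatible with it. The result $M'$ of both surgeries is spin. It is obtained by surgery on a loop in
$\Sigma$, and also by surgery on a loop in $S^4$. Every loop in a simply connected $4$-manifold is
isotopic to a trivial one. Since $M'$ is spin, we conclude that
$\Sigma\#(S^2\times S^2)\cong M'\cong S^2\times S^2$.
\end{proof}

\begin{theorem}\label{thm:noncontr}
Let $X$ be the connected sum of $k$ copies of $S^2\times S^2$ and $n$ copies of $\CP^2$, where
$k+n\ge1$. Then $\fR^+(X)$ is non-empty and is not $(4k+5)$-connected. In particular, the spaces
$\fR^+(\CP^2)$ and $\fR^+(S^2\times S^2)$ are not contractible.
\end{theorem}

\begin{proof}
Connected sums of PSC manifolds admit PSC metrics \cite{GL}. The space $\fR^+(X)$ does not depend on
the orientation, so we orient $X$ as $k(S^2\times S^2)\#n\overline{\CP}{}^2$. Then $b^+(X)=k$.

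Form the equivariant connected sum of the involutions of Example \ref{ex:standard} and the covering
involution of $\Sigma$. This is an admissible involution on $X\#\Sigma$, and it has real degree $3$
by Theorem \ref{thm:Mi}. By Theorem \ref{thm:HKM} or Lemma \ref{lem:dissolve}, we may regard it as
an involution $\iota$ of $X$.

Suppose that $\fR^+(X)$ is $(4k+5)$-connected, and put $m=4k+6$. Extending over one hemisphere at a
time, we obtain a map $S^m\to\fR^+(X)$ with $g_{-x}=\iota^*g_x$. Proposition \ref{prop:obstruction}
then says that $2^{2k+3}$ divides $2^{2k-1}\cdot 8=2^{2k+2}$, which is false.
\end{proof}

\begin{remark}
Up to orientation, the manifolds in Theorem \ref{thm:noncontr} include every
$k\CP^2\#n\overline{\CP}{}^2$ with $k\ne n$. In particular they include every del Pezzo surface
except $\CP^2\#\overline{\CP}{}^2$. The method does not apply to $k\CP^2\#k\overline{\CP}{}^2$ with
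$k\ge1$. For an admissible involution on such a manifold, $c_1$ would be an anti-invariant class of
square zero. The anti-invariant classes form a negative definite lattice, so $c_1$ would vanish and
the manifold would be spin.
\end{remark}

\end{document}
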